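\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\title[Regularity for admissible solutions of the $\sigma_k$ equation]{A regularity criterion for admissible viscosity solutions of the $\sigma_k$ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

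\begin{document}

\begin{abstract}
We show that an admissible viscosity solution of $\sigma_k(D^2u)=f$, with $f$ positive and $C^\alpha$, is $C^{2,\alpha}$ if and only if each affine function touches it from below, to first order, only on a set of zero $(n-k+1)$-dimensional Hausdorff measure. No convexity is assumed. Through each singular point passes a set of dimension at least $n-k+1$ on which the solution is affine. This set can be curved.
\end{abstract}

\maketitle

\section{Introduction}

Let $2\le k\le n$ and let $\Omega\subset\R^n$ be open. This paper concerns the equation
\begin{equation}\label{eq:main}
 \sigma_k(D^2u)=f(x)>0\qquad\text{in }\Omega
\end{equation}
on the cone $\Gamma_k=\{A:\sigma_1(A),\dots,\sigma_k(A)>0\}$. A continuous function $u$ is \emph{$k$-convex} if every $C^2$ function touching it from above has Hessian in $\ol\Gamma_k$ at the contact point. It is an \emph{admissible viscosity solution} if, in addition, these test functions satisfy $\sigma_k\ge f$, and test functions from below with Hessian in $\Gamma_k$ satisfy $\sigma_k\le f$. Throughout,
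\[
 m:=n-k+1 .
\]

For $k\ge3$, solutions need not be $C^2$ \cite{Pog,Urbas}. Pogorelov's function $(1+x_1^2)(x_2^2+\dots+x_k^2)^{1-1/k}$ solves \eqref{eq:main} near the origin with $f$ smooth, and it meets its supporting plane along a subspace of dimension $m$. Chen, Liu and Zhou \cite{CLZ} proved that such contact sets are the only obstruction to $C^2$ regularity when $k=3$, $f$ is Lipschitz and $u$ is \emph{convex}. We remove the convexity assumption, for every $k$ and for H\"older $f$. For an affine function $L$ put
\[
 E_L:=\Big\{x\in\Omega:\ u(x)=L(x),\quad \liminf_{y\to x}\frac{u(y)-L(y)}{|y-x|}\ge0\Big\},
\]
and consider the condition
\begin{equation}\label{S}
 \cH^{m}(E_L)=0\quad\text{for every affine function }L. \tag{S}
\end{equation}

\begin{theorem}\label{thm:main}
Let $u$ be an admissible viscosity solution of \eqref{eq:main}, where $f\in C^\alpha_{\rm loc}(\Omega)$ and $0<\alpha<1$. Then
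\[
 \eqref{S}\quad\Longleftrightarrow\quad u\in C^{2,\alpha}_{\rm loc}(\Omega)\quad\Longleftrightarrow\quad u\in C^2(\Omega).
\]
If $f$ is only continuous, \eqref{S} implies $u\in W^{2,p}_{\rm loc}(\Omega)$ for all $p<\infty$.
\end{theorem}

\begin{remark}
If $u$ is convex, a nonempty $E_L$ is the contact set of a supporting plane. It is convex, so \eqref{S} says that its dimension is at most $n-k$. For $k=3$ this is the strict $3$-convexity condition of \cite{CLZ}. Thus Theorem \ref{thm:main} contains \cite[Theorem 1.1]{CLZ}.
\end{remark}

We also describe the set $\Sigma$ of points having no neighborhood in which $u$ is $C^2$.

\begin{theorem}\label{thm:leaf}
Let $u$ and $f\in C^\alpha_{\rm loc}(\Omega)$ be as above. Suppose that $x_0\in\Sigma$ and $\ol B_R(x_0)\subset\Omega$. Then there are an affine function $L$ and a compact connected set $Z\subset\Sigma\cap\ol B_R(x_0)$, which contains $x_0$ and meets $\partial B_R(x_0)$, such that
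\[
 u=L\ \text{ on }Z,\qquad \cH^m(Z\cap E_L)\ge c(n,k)R^m .
\]
In particular, $\Sigma$ is empty if $\cH^m(\Sigma)=0$.
\end{theorem}

Without convexity it is not enough to exclude flat pieces of the graph, already in the setting of \cite{CLZ}.

\begin{proposition}\label{prop:example}
Let $k=3$ and $n\ge4$. In a small ball there is an admissible viscosity solution of \eqref{eq:main}, with $f$ Lipschitz, whose singular set is a curved minimal submanifold of dimension $m$. It is not affine on any open piece of an $m$-plane.
\end{proposition}

For $k=n$ these theorems are due to Caffarelli \cite{Caf1,Caf2}. For $k=2$ there are no singular points. Mooney \cite{Mooney1} proved this for convex solutions with constant $f$, and variable $f$ was treated in \cite{CJTZ,ZZ}. For admissible solutions, Warren and Yuan \cite{WY} and Shankar and Yuan \cite{SY} settled dimensions three and four, Li and Wu \cite{LW} all dimensions, and Chen, Zhou and Zhu \cite{CZZ} the case of H\"older $f$. Minimal hypersurfaces appear as candidates for singular sets in \cite{Mooney2}.

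For $3\le k<n$, Chou and Wang \cite{CW} bounded the Hessian in the presence of a $k$-convex barrier. Hu \cite{Hu} obtained sharp Hausdorff bounds for the singular set of convex solutions. The closest results without convexity assume some regularity of $u$ in advance. For H\"older $f$, Lyu \cite{Lyu} proved that $u$ is $C^{2,\alpha}$ if it lies in $W^{2,k(k-1)/2}$, or in $C^{1,\beta}$ with $\beta>1-2/k$. Jin, Liu and Zhang \cite{JLZ} proved this if the error of mollification at scale $r$ is $o(r^{2-2/k})$ along a sequence. Lyu uses his hypotheses to produce barriers, and he notes that barriers exclude flat $m$-dimensional pieces of the graph. For convex $u$ a quadratic barrier can be written down \cite{Mooney1,CLZ}. The new point here is Theorem \ref{thm:current}, which shows without convexity that a barrier can fail to exist only if some $E_L$ is large.

The argument runs as follows. If there is no barrier, the Hahn--Banach theorem gives a Green current along which $u$ is harmonic. This duality is that of Duval and Sibony \cite{DS} and Harvey and Lawson \cite{HL}. The current is degenerate, and an algebraic inequality then bounds the variation of $Du$ along it, but not by a small constant. Averaging over many scales supplies the missing smallness. It follows that tangent cones of $u$ can only increase along the current, which forces $u$ to be affine there. This step was suggested by Kiselman's treatment of Lelong numbers \cite{Kis}. When a barrier exists we prove $u\in C^{1,\beta}$ for all $\beta<1$, and finish with Lyu's theorem (Theorem \ref{thm:Lyu} below).

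Section \ref{sec:current} studies Green currents. Section \ref{sec:Pog} contains the estimates for smooth solutions. The three results above are proved in Section \ref{sec:reg}, and the algebraic inequality in Appendix \ref{app}.

We write $a:A=\tr(aA)$, $|\xi|_a^2=a\xi\cdot\xi$ and $G=\sigma_k^{1/k}$. Eigenvalues are ordered $\lambda_1\ge\dots\ge\lambda_n$, and $\lambda|i$ is $\lambda$ with $\lambda_i$ deleted. A smooth function is \emph{admissible} if its Hessian lies in $\Gamma_k$. We use the following standard facts \cite{Garding,CNS,TW,Wang}.
\begin{enumerate}
\item[(F1)] On $\Gamma_k$, the functions $G$ and $\log(\sigma_k/\sigma_1)$ are concave and increasing. Hence $(\sigma_k^{ij})/\sigma_k\ge I/\sigma_1$. Also $|A|\le\tr A$.
\item[(F2)] If $A\in\Gamma_j$ and $|\nu|=1$, then $A|_{\nu^\perp}\in\Gamma_{j-1}$ and $\sigma_{j-1}(A|_{\nu^\perp})=D\sigma_j(A)[\nu\otimes\nu]$.
\item[(F3)] If $X\in\Gamma_j$ and $Y$ is symmetric, then $\sigma_j(Y-tX)=\sigma_j(X)\prod_{i=1}^j(t_i-t)$ with real $t_i$, and $Y-tX\in\ol\Gamma_j$ exactly when $t\le\min t_i$.
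\item[(F4)] A continuous function is $k$-convex if and only if its mollifications have Hessians in $\ol\Gamma_k$.
\end{enumerate}

\section{Green current approach}\label{sec:current}

In this section $B=B_R(0)$, and $u$ is $k$-convex and $M$-Lipschitz in a neighborhood of $\ol B$. A \emph{kernel} is a function $0\le\rho\in C_c^\infty(B_1)$ of integral one, not necessarily even. We put
\[
 u_r(x)=\int u(x+rz)\rho(z)\,dz ,
\]
and assume that $\sigma_k(D^2u_r)\ge f_0>0$ on $\ol B$ for small $r$. Constants may depend on $n,k,M,R,\rho$. Let
\[
 \cK=\{a\text{ symmetric}:\ \tr a=1,\ a:A\ge0\text{ for all }A\in\Gamma_k\}.
\]
This is a compact convex set of nonnegative matrices. Since $\Gamma_k$ is open, $a:A>0$ for $a\in\cK$ and $A\in\Gamma_k$.

A \emph{barrier} at $x_0\in B$ is an admissible $w\in C^\infty(\ol B)$ with $w(x_0)>u(x_0)$ and $w<u$ on $\partial B$. A \emph{null current} at $x_0$ consists of a finite positive measure $\tau$ on $\ol B$, a Borel map $a:\ol B\to\cK$ and a probability measure $\mu$ on $\partial B$ such that
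\begin{equation}\label{eq:green}
 \int a:D^2\varphi\,d\tau=\int\varphi\,d\mu-\varphi(x_0)\quad\text{for all smooth }\varphi,\qquad \int u\,d\mu=u(x_0).
\end{equation}
The choices $\varphi=|x|^2$ and $\varphi=u_r$ give
\begin{equation}\label{eq:mass}
 2\tau(\ol B)=R^2-|x_0|^2,\qquad 0\le\int a:D^2u_r\,d\tau\le2Mr .
\end{equation}

\begin{theorem}\label{thm:current}
If there is no barrier at $0$, then there are a null current at $0$ and an affine function $L$ such that $u=L$ on $\supp\tau$ and $\tau$-almost every point lies in $E_L$.
\end{theorem}

\subsection{Null currents}

\begin{lemma}\label{lem:dual}
If there is no barrier at $x_0\in B$, there is a null current at $x_0$. For any null current at $x_0$, the set $\supp\tau$ is connected and contains $x_0$ and $\supp\mu$, and there is no barrier at any point of $B\cap\supp\tau$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of pairs $(g,S)\in C(\partial B)\times C(\ol B;\mathrm{Sym}_n)$ for which some smooth $\varphi$ satisfies
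\[
 \varphi-\varphi(x_0)<g\ \text{ on }\partial B,\qquad D^2\varphi+S\in\Gamma_k\ \text{ on }\ol B .
\]
It is an open convex cone. It does not contain $(u-u(x_0),0)$, since otherwise $\varphi$ plus a suitable constant would be a barrier. So some nonzero pair of measures $(\mu,T)$ is nonnegative on $\ol{\mathcal C}$ and nonpositive at $(u-u(x_0),0)$.

The closure $\ol{\mathcal C}$ contains $(g,0)$ for $g\ge0$, and $(0,S)$ for $S$ with values in $\ol\Gamma_k$. Hence $\mu\ge0$ and $T=a\tau$, with $\tau=\tr T\ge0$ and $a\in\cK$. It also contains $\pm(\varphi-\varphi(x_0),-D^2\varphi)$, so
\[
 \int a:D^2\varphi\,d\tau=\int(\varphi-\varphi(x_0))\,d\mu .
\]
The choice $\varphi=|x|^2$ shows that $\mu\neq0$, and we normalize $\mu(\partial B)=1$. Then $\int u\,d\mu\le u(x_0)$. The reverse inequality follows by taking $\varphi=u_r$ and $r\to0$.

Testing \eqref{eq:green} with bump functions shows that $\supp\tau$ contains $x_0$ and $\supp\mu$. Let $Z'\not\ni x_0$ be open and closed in $\supp\tau$. Let $\zeta$ be $1$ near $Z'$ and $0$ near the rest of $\supp\tau$. Testing with $\zeta$ and $\zeta|x|^2$ gives $\mu(Z')=0$ and then $\tau(Z')=0$. So $Z'$ is empty.

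Finally, let $w$ be a barrier at $x_1$. The function $v$ equal to $\max(u,w)$ in $B$ and to $u$ outside $B$ is $k$-convex, and
\[
 \lim_{r\to0}\int a:D^2v_r\,d\tau=\int u\,d\mu-v(x_0)\le0 .
\]
The integrand is nonnegative, and near $x_1$ it tends to $a:D^2w>0$. Hence $x_1\notin\supp\tau$.
\end{proof}

The next proof uses the dual form of Aleksandrov's estimate; compare \cite{BKR}, and \cite[Lemma 3.2]{Lyu} for the use of projections.

\begin{lemma}\label{lem:size}
For a null current, $\det a=0$ holds $\tau$-a.e., and every Borel set $E$ satisfies $\tau(E)\le C(n,k)R\,\cH^m(E)^{1/m}$.
\end{lemma}

\begin{proof}
Let $\pi$ be the projection onto $d$ of the coordinates, and $a_\pi$ the corresponding principal block of $a$. For smooth $g>0$, solve $\det D^2\varphi=g^d$ in the $d$-dimensional ball of radius $2R$, with $\varphi$ convex and zero on the boundary. Then $-CR\|g\|_{L^d}\le\varphi\le0$ by Aleksandrov's estimate, and $a:D^2(\varphi\circ\pi)\ge(\det a_\pi)^{1/d}g\circ\pi$. We insert this in \eqref{eq:green} and let $g$ approximate indicator functions of open sets. This gives
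\begin{equation}\label{eq:ABP}
 \int_E(\det a_\pi)^{1/d}\,d\tau\le CR\,|\pi(E)|^{1/d},
\end{equation}
where $|\cdot|$ is outer Lebesgue measure.

Orthogonal projections of rank $k$ lie in $\Gamma_k$, so every $a\in\cK$ has rank at least $m$. By compactness, every $a\in\cK$ has a principal $m$-minor at least $c(n,k)$. The second claim follows from \eqref{eq:ABP} with $d=m$.

By \eqref{eq:ABP} with $d=n$, the restriction of $\tau$ to $\{\det a>0\}$ is absolutely continuous. Since $|D^2u_r|\le\Delta u_r$, the Hessian of $u$ is a Radon measure. So $D^2u_r(x)$ has a limit $A(x)$ for Lebesgue-a.e.\ $x$, and $A(x)\in\Gamma_k$ because $\sigma_k(A(x))\ge f_0$. Thus $\lim a:D^2u_r>0$ at $\tau$-a.e.\ point of $\{\det a>0\}$. By \eqref{eq:mass} and Fatou's lemma this set is $\tau$-null.
\end{proof}

\subsection{Logarithmic averages}

Degeneracy of $a$ is used through the following lemma, proved in Appendix \ref{app}.

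\begin{lemma}\label{lem:alg}
Let $a\in\cK$ and $A\in\ol\Gamma_k$. Put $s=\max(0,-\lambda_n(A))$ and $Q(z)=Az\cdot z+2s|z|^2$. Then, with $C=C(n,k)$,
\begin{equation}\label{eq:alg1}
 |Az|_a^2\le CQ(z)\,(a:A)+Cs^2|z|^2 .
\end{equation}
If $a\nu=0$ for a unit vector $\nu$, then also
\begin{equation}\label{eq:alg2}
 s^2(z\cdot\nu)^2\le CQ(z)\,(a:A).
\end{equation}
\end{lemma}

Fix a mollifier supported in $B_2$ and positive on $\ol B_1$, and denote the corresponding mollification by $\tilde u_r$. For small $0<r_0<r_1$ with $J=\log(r_1/r_0)\ge1$, define
\[
 \phi(x)=\frac1J\int_{r_0}^{r_1}\partial_ru_r(x)\,\frac{dr}r .
\]
This function is smooth, and $|\phi|\le M$.

\begin{lemma}\label{lem:log}
Let $x\in\ol B$ and $a\in\cK$ with $\det a=0$. Put $b(r)=r^{-1}a:D^2\tilde u_r(x)$. Then
\begin{gather}
 D^2u_r(x)\ge-C\sqrt{b(r)}\,I,\qquad \partial_r^2u_r(x)\ge-C\sqrt{b(r)},\label{eq:semi}\\
 |D\phi(x)|_a^2\le CJ^{-1-\frac1{2n}}\,\cB,\qquad\text{where }\ \cB=\int_{r_0}^{r_1}b(r)\,\frac{dr}r .\label{eq:log}
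\end{gather}
\end{lemma}

\begin{proof}
These inequalities pass to uniform limits, so by (F4) we may take $u$ smooth. Let $\nu$ be a unit vector in $\ker a$. For $z\in B_1$ let $A=D^2u(x+rz)$, and let $s$ and $Q=Q(z)$ be as in Lemma \ref{lem:alg}. Then
\[
 \int_{B_1}|A|\,dz\le\int_{B_1}\tr A\,dz\le\frac Cr,\qquad\int_{B_1}a:A\,dz\le Crb(r).
\]
Applying \eqref{eq:alg2} to the vector $\nu$, and then \eqref{eq:alg1}, gives $s^2+|\sqrt a\,A|^2\le C|A|(a:A)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:L1}
 \int_{B_1}\big(s+|\sqrt a\,A|\big)\,dz\le C\sqrt{b(r)} .
\end{equation}
Since $\partial_r^2u_r(x)=\int(Az\cdot z)\rho\,dz$, this proves \eqref{eq:semi}.

We turn to \eqref{eq:log}. If $\cB=0$, it follows from \eqref{eq:L1}, so assume $\cB>0$. Let $\eps=J^{-1/4}$, and let $0\le\kappa\le1$ be a smooth function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Write $\kappa_\eps(z)=\kappa(z\cdot\nu/\eps)$ and
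\[
 D\partial_ru_r(x)=\int Az\,\rho\,(1-\kappa_\eps)\,dz+\int Az\,\rho\,\kappa_\eps\,dz=:V_1(r)+V_2(r).
\]

\textbf{Step 1:} Away from $\nu^\perp$. Where $|z\cdot\nu|\ge\eps$, Lemma \ref{lem:alg} gives $|Az|_a^2\le C\eps^{-2}Q\,(a:A)$. Hence
\[
 |V_1|_a\le\frac C\eps\sqrt{e(r)\,b(r)},\qquad\text{where }\ e(r):=r\int Q\rho\,dz\le r\,\partial_r^2u_r(x)+Cr\sqrt{b(r)} .
\]
Put $r_*=\cB^{-1/2}$, and split $[r_0,r_1]$ at $r_*$. Since $|\partial_ru_r|\le M$,
\[
 \int_{r\le r_*}e(r)\,\frac{dr}r\le2M+C\int_{r\le r_*}r\sqrt{b(r)}\,\frac{dr}r\le2M+Cr_*\sqrt\cB\le C .
\]
For $r\ge r_*$ we use the bound $|V_1|\le C/r$. Together these give
\[
 \int_{r_0}^{r_1}|V_1|_a\,\frac{dr}r\le\frac C\eps\sqrt\cB+\frac C{r_*}\le\frac C\eps\sqrt\cB .
\]

\textbf{Step 2:} Near $\nu^\perp$. Let $U(z)$ be $\sqrt a\,Du(x+rz)$ minus its mean over $B_1$. By \eqref{eq:L1} and the Sobolev--Poincar\'e inequality, $\|U\|_{L^{n/(n-1)}(B_1)}\le Cr\sqrt{b(r)}$. Since $(z\cdot D)U=r\sqrt a\,Az$,
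\[
 \sqrt a\,V_2=-\frac1r\int U\operatorname{div}(z\rho\kappa_\eps)\,dz .
\]
The function $z\cdot D\kappa_\eps=(z\cdot\nu/\eps)\,\kappa'(z\cdot\nu/\eps)$ is bounded independently of $\eps$. So the divergence is bounded, and it is supported in a set of measure at most $C\eps$. H\"older's inequality gives $|V_2|_a\le C\eps^{1/n}\sqrt{b(r)}$, whence
\[
 \int_{r_0}^{r_1}|V_2|_a\,\frac{dr}r\le C\eps^{1/n}\sqrt{J\cB}.
\]

Adding the two steps, $J|D\phi(x)|_a\le C\big(J^{1/4}+J^{\frac12-\frac1{4n}}\big)\sqrt\cB$. This is \eqref{eq:log}.
\end{proof}

Given a null current, we use Lemma \ref{lem:log} with $a=a(x)$ and write $b(x,r)$. As in \eqref{eq:mass},
\begin{equation}\label{eq:b}
 \int b(x,r)\,d\tau\le4M,\qquad\text{and so}\qquad\int\!\!\int_0^r\sqrt{b(x,t)}\,dt\,d\tau\le Cr .
\end{equation}

\subsection{Tangent cones}

We say that $u$ has \emph{tangent cone} $h_x$ at $x$ if $(u(x+rz)-u(x))/r\to h_x(z)$ locally uniformly as $r\to0$. Then $h_x$ is homogeneous of degree one, and
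\begin{equation}\label{eq:conv}
 Du_r(x)\to\int Dh_x\,\rho,\qquad\partial_ru_r(x)\to\int(z\cdot Dh_x)\rho=\int h_x\rho .
\end{equation}

\begin{lemma}\label{lem:cone}
For a null current and $\tau$-a.e.\ $x$, the function $u$ has a convex tangent cone $h_x$, and $a(x)Dh_x$ is constant.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:size} and \eqref{eq:b}, at $\tau$-a.e.\ $x$ we have $\det a(x)=0$ and $\sqrt{b(x,\cdot)}$ is integrable near $0$. By \eqref{eq:semi}, the bounded function $\partial_ru_r(x)$ then has a limit as $r\to0$, for every kernel. Hence so does $(u_r(x)-u(x))/r$. The rescalings of $u$ are uniformly Lipschitz, so they converge to a tangent cone $h_x$.

Choose $r_j\to0$ with $r_j\sqrt{b(x,r_j)}\to0$. For every kernel, $\int\rho\,D^2h_x=\lim r_jD^2u_{r_j}(x)$. This matrix is nonnegative by \eqref{eq:semi}, and its pairing with $a(x)$ is at most $\lim Cr_j^2b(x,r_j)=0$. Thus $D^2h_x\ge0$ and $a(x)D^2h_x=0$ in $B_1$, and everywhere by homogeneity.
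\end{proof}

\begin{proposition}\label{prop:affine}
Consider a null current at $x_0$. Suppose that $u$ has a tangent cone at $x_0$ and that $h_{x_0}(z)\ge p\cdot z$ for all $z$. Then $h_x(z)\ge p\cdot z$ for $\tau$-a.e.\ $x$, and $u$ equals $L(x):=u(x_0)+p\cdot(x-x_0)$ on $\supp\tau$.
\end{proposition}

\begin{proof}
For smooth $v$ and $\chi$, test \eqref{eq:green} with $-q\chi(v)$, where $q=R^2-|x|^2$. This gives
\begin{multline}\label{eq:test}
 2\int\chi(v)\,d\tau=q(x_0)\chi(v(x_0))+\int q\chi'(v)\,a:D^2v\,d\tau\\
 +\int\big(2\chi'(v)\,aDq\cdot Dv+q\chi''(v)|Dv|_a^2\big)\,d\tau .
\end{multline}

First take $v=\phi$, and take $\chi\ge0$ nonincreasing with zero set $[\int h_{x_0}\rho,\infty)$. By \eqref{eq:log} and \eqref{eq:b}, $\int|D\phi|_a^2\,d\tau\le CJ^{-1/(2n)}$. Integration by parts in $r$ gives
\[
 J\phi=\frac{u_{r_1}}{r_1}-\frac{u_{r_0}}{r_0}+\int_{r_0}^{r_1}\frac{u_r}{r^2}\,dr,\qquad\text{so}\qquad a:D^2\phi\ge-\frac{a:D^2u_{r_0}}{Jr_0}.
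\]
Since $\chi'\le0$, \eqref{eq:mass} shows that the second term on the right of \eqref{eq:test} is at most $C/J$. Let $r_1\to0$ and $J\to\infty$. By \eqref{eq:conv}, $\phi(x)\to\int h_x\rho$ at $x_0$ and $\tau$-a.e. Therefore $\int\chi(\int h_x\rho)\,d\tau=0$, that is, $\int h_x\rho\ge\int h_{x_0}\rho$ for $\tau$-a.e.\ $x$. Using a countable dense family of kernels, we get
\[
 h_x(z)\ge h_{x_0}(z)\ge p\cdot z\qquad\text{for $\tau$-a.e.\ }x .
\]

Let $\xi$ lie in the range of $a(x)$. By Lemma \ref{lem:cone}, $\partial_\xi h_x$ is a constant $c$, and $\pm c=h_x(\pm\xi)\ge\pm p\cdot\xi$. So $c=p\cdot\xi$. By \eqref{eq:conv} and dominated convergence, $\int|Du_r-p|_a^2\,d\tau\to0$ as $r\to0$.

Now take $v=u_r-L$ and $\chi(t)=t^2$ in \eqref{eq:test}. By this limit and \eqref{eq:mass}, every term on the right tends to zero. Hence $\int(u-L)^2\,d\tau=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:current}]
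Take a null current at $0$. Its support contains $0$, so by Lemma \ref{lem:cone} there are points $x_j\to0$ of the support at which $u$ has a convex tangent cone. Choose $p_j$ with $h_{x_j}(z)\ge p_j\cdot z$; then $|p_j|\le M$. By Lemma \ref{lem:dual} there is no barrier at $x_j$, so there is a null current $(\tau_j,a_j,\mu_j)$ at $x_j$. Proposition \ref{prop:affine} gives affine functions $L_j$ with $\int(u-L_j)^2\,d\tau_j=0$.

Put $\bar z=\int z\rho\,dz$. By Proposition \ref{prop:affine}, \eqref{eq:semi} and \eqref{eq:conv}, for $\tau_j$-a.e.\ $x$,
\[
 \frac{u_r(x)-u(x)}r\ge p_j\cdot\bar z-C\int_0^r\sqrt{b_j(x,t)}\,dt ,
\]
where $b_j$ is formed with $a_j$. By \eqref{eq:b},
\begin{equation}\label{eq:uniform}
 \int\Big(p_j\cdot\bar z-\frac{u_r-u}r\Big)_+d\tau_j\le Cr,
\end{equation}
with $C$ independent of $j$.

Along a subsequence, $p_j\to p$ and $L_j\to L$, and $a_j\tau_j\to a\tau$ and $\mu_j\to\mu$ weakly. The limit is a null current at $0$, and $\int(u-L)^2\,d\tau=0$. Inequality \eqref{eq:uniform} passes to the limit. Letting $r\to0$ and using Lemma \ref{lem:cone}, we find $\int h_x\rho\ge p\cdot\bar z$ for $\tau$-a.e.\ $x$. Varying $\rho$ gives $h_x(z)\ge p\cdot z$, so $x\in E_L$.
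\end{proof}

\section{Pogorelov-type estimates for smooth solutions}\label{sec:Pog}

Here we show that a barrier yields a $C^{1,\beta}$ estimate which involves no derivatives of $f$. Lyu's $W^{2,p}$ estimate \cite{Lyu} also starts from a barrier. We include a direct proof of the statement we need. Again $B=B_R(0)$.

The first lemma is known \cite{LMZ,He}. The proof below uses the method of Ishii and Lions \cite{IL}.

\begin{lemma}\label{lem:Lip}
Let $v\in C^\infty(\ol B_d(x_0))$ be admissible, with $d\le1/2$ and $0<f_0\le\sigma_k(D^2v)\le f_1$. Then $|Dv(x_0)|\le C(n,k,d,f_0,f_1,\osc v)$.
\end{lemma}

\begin{proof}
Let $\omega(t)=t-t^{3/2}/2$ and $N=4d^{-2}\osc v$. It suffices to show that, for large $\Lambda$,
\[
 v(x)-v(y)-\Lambda\omega(|x-y|)-N|x-x_0|^2\le0\qquad\text{on }\ol B_d(x_0)\times\ol B_d(x_0).
\]
A positive maximum would be attained at interior points $x\ne y$. Put $\theta=(x-y)/|x-y|$, $X=D^2v(x)$, $Y=D^2v(y)$ and $O=I-2\theta\otimes\theta$. We have $\omega''\le-3/8$ on $(0,1]$. The second derivative tests in the directions $(\theta,0)$ and $(\xi,O\xi)$ give
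\[
 X\theta\cdot\theta\le2N-\tfrac38\Lambda,\qquad OYO\ge X+\tfrac32\Lambda\,\theta\otimes\theta-2NI .
\]
Let $X_t=X+t(\frac14\Lambda\,\theta\otimes\theta-2NI)$ for $0\le t\le1$. Then $X_t\theta\cdot\theta\le0$. As long as $X_t\in\Gamma_k$, expansion in the row and column of $\theta$ shows that $\sigma_{k-1}(X_t|_{\theta^\perp})\ge\sigma_{k-1}(X_t)$. By (F2) and Maclaurin's inequality,
\[
 \frac d{dt}\sigma_k(X_t)\ge\big(\tfrac14\Lambda-2nN\big)\sigma_{k-1}(X_t)\ge c\Lambda\,\sigma_k(X_t)^{1-1/k}.
\]
So $X_t$ stays in $\Gamma_k$, and $\sigma_k(Y)\ge\sigma_k(X_1)>f_1$ for large $\Lambda$, a contradiction.
\end{proof}

The next lemma is the estimate of Chou and Wang \cite{CW}, with the equation required only on an open subset.

\begin{lemma}\label{lem:CW}
Let $v,w\in C^\infty(\ol B)$ be admissible, and let $\psi=w-v$ be negative on $\partial B$. Suppose that $\psi,|Dv|,|Dw|\le M$ on $\{\psi>0\}$, and that $\sigma_k(D^2v)=f_+$ on an open set $U$, where $f_+\in C^\infty(\ol B)$ is positive. Then
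\[
 \sup_B\psi_+^4\Delta v\le2n\max\Big\{C_*,\ \sup_{B\setminus U}\psi_+^4\Delta v\Big\},\qquad C_*=C_*(n,k,M,\min f_+,\|f_+\|_{C^2}).
\]
\end{lemma}

\begin{proof}
Let $\gamma=1/(8M^2)$, and consider a maximum point of $\psi_+^4\lambda_1e^{\gamma|Dv|^2}$. Since $\lambda_1\le\Delta v\le n\lambda_1$, it suffices to bound $\psi\lambda_1$ when this point lies in $U$ and $\lambda_1\ge1$ there. Diagonalize $D^2v$ at the point, and put $y_i=v_{11i}/\lambda_1$. The function $\log v_{11}+4\log\psi+\gamma|Dv|^2$ has a local maximum, so
\begin{equation}\label{eq:crit}
 y_i+4\psi_i/\psi+2\gamma v_i\lambda_i=0 .
\end{equation}
We apply $G^{ii}\partial_{ii}$, and use $G^{ii}w_{ii}\ge0$, the differentiated equation and concavity. This gives
\begin{multline*}
 0\ge\sum_{\lambda_i<\lambda_1}\frac{2\lambda_1(G^{ii}-G^{11})}{\lambda_1-\lambda_i}\,y_i^2-\sum_iG^{ii}\Big(y_i^2+\frac{4\psi_i^2}{\psi^2}\Big)+2\gamma\sum_iG^{ii}\lambda_i^2-\frac C\psi ,
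\end{multline*}
and the terms of the first sum are nonnegative. By \eqref{eq:crit},
\begin{equation}\label{eq:two}
 y_i^2+\frac{4\psi_i^2}{\psi^2}\le\gamma\lambda_i^2+\frac C{\psi^2},\qquad y_i^2+\frac{4\psi_i^2}{\psi^2}\le\frac32y_i^2+\gamma\lambda_i^2 .
\end{equation}

Suppose $\lambda_n\le-\lambda_1/7$. The first bound in \eqref{eq:two} and $G^{nn}\ge\frac1n\sum G^{ii}\ge c$ give $0\ge(c\lambda_1^2-C\psi^{-2})\sum G^{ii}-C/\psi$. So $\psi\lambda_1\le C$.

Suppose $\lambda_n>-\lambda_1/7$. If $G^{ii}>7G^{11}$, the coefficient of $y_i^2$ in the first sum is at least $\frac32G^{ii}$, and we use the second bound in \eqref{eq:two}. For the other indices we use the first. This gives $0\ge G^{11}(\gamma\lambda_1^2-C\psi^{-2})-C/\psi$. Since $G^{11}\ge c/\lambda_1$ by (F1), again $\psi\lambda_1\le C$.
\end{proof}

For the rest of the section let $f,f_+\in C^\infty(\ol B)$ satisfy
\begin{equation}\label{eq:eta}
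 0<f_0\le f<f_+<e^\eta f ,
\end{equation}
with $\eta$ below a small absolute constant. Let $u\in C^\infty(\ol B)$ be an admissible solution of $\sigma_k(D^2u)=f$. Let $\mathcal V$ be the class of admissible $v\in C^\infty(\ol B)$ with $v=u$ on $\partial B$ and $f\le\sigma_k(D^2v)\le f_+$. By comparison, every $v\in\mathcal V$ satisfies
\begin{equation}\label{eq:sandwich}
 u-C(R^2-|x|^2)\le v\le u,\qquad C=C(n,k,\max f_+).
\end{equation}

The following construction is a variant of the adaptive Dirichlet problem of Chen, Zhou and Zhu \cite{CZZ}. Its last step uses (F3) in the same way as \cite[Lemma 2.1]{JLZ}.

\begin{lemma}\label{lem:step}
Let $K=2(k+1)^{k-1}$. For each $v\in\mathcal V$ there is $v'\in\mathcal V$ such that $\sigma_k(D^2v')=f_+$ on $\{\Delta v'>eK\Delta v\}$ and
\begin{equation}\label{eq:contract}
 u+\eta v\le(1+\eta)v' .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1:} Existence. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For $0\le t\le1$ put
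\[
 \cF(A,x)=\log\frac{\sigma_k(A)}{f(x)}-t\,\log\frac{f_+(x)}{f(x)}\;\chi\Big(\log\frac{\tr A}{K\Delta v(x)}\Big).
\]
We solve $\cF(D^2v',x)=0$ with $v'=u$ on $\partial B$ by the continuity method, starting from $v'=u$ at $t=0$. Every admissible solution lies in $\mathcal V$. The constants in this step may depend on $u,v,f,f_+$.

For small $\eta$, the difference $\cF-\log(\sigma_k/\sigma_1)$ is an increasing concave function of $\tr A$. By (F1), $\cF$ is concave in $A$ and $(\cF^{ij})\ge\frac12(\sigma_k^{ij})/\sigma_k$. In particular $\sum\cF^{ii}\ge c$ at a solution. Moreover, $\cF$ is orthogonally invariant in $A$, and $D_x\cF$ is bounded.

On $\partial B$, \eqref{eq:sandwich} gives $0\le\partial_\nu(v'-u)\le C$ for the outer normal $\nu$. So the tangential Hessian
\[
 D^2v'|_{\nu^\perp}=D^2u|_{\nu^\perp}+R^{-1}\partial_\nu(v'-u)\,I
\]
is bounded, and its $\sigma_{k-1}$ is at least $\sigma_{k-1}(D^2u|_{\nu^\perp})\ge c$. For a rotation field $T=x_p\partial_q-x_q\partial_p$, the function $T(v'-u)$ vanishes on $\partial B$ and satisfies $|\cF^{ij}\partial_{ij}T(v'-u)|\le C\sum\cF^{ii}$. Hence $|T(v'-u)|\le C(R^2-|x|^2)$, which bounds the mixed second derivatives on $\partial B$. Then $\sigma_k(D^2v')=v'_{\nu\nu}\,\sigma_{k-1}(D^2v'|_{\nu^\perp})+O(1)$ bounds $v'_{\nu\nu}$.

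On $\{\Delta v'>eK\Delta v\}$ the equation reads $\sigma_k(D^2v')=f^{1-t}f_+^t$. By concavity, $\Delta v'+C|x|^2$ has no interior maximum in this set if $C$ is large. So $D^2v'$ stays in a compact subset of $\Gamma_k$. The global Evans--Krylov and Schauder estimates give bounds of all orders, and we obtain $v'$ at $t=1$.

\textbf{Step 2:} Proof of \eqref{eq:contract}. If it fails, then for small $\eps>0$ the function $u+\eta v-(1+\eta)v'+\eps|x|^2$ has an interior maximum. At that point $A=D^2u$, $Y=D^2v$ and $X=D^2v'$ satisfy
\begin{equation}\label{eq:AYX}
 A+\eta Y<(1+\eta)X .
\end{equation}
By concavity and monotonicity of $G$, we get $\sigma_k(X)>f$. So $\chi>0$ there, and $\tr X>K\tr Y$.

Let $s_i$ and $t_i$ be the positive numbers given by (F3) for $A$ and $Y$ relative to $X$. Then $\prod s_i,\ \prod t_i\ge e^{-\eta}$, and hence $\sum s_i\ge k-\eta$. Applying $D\sigma_k(X)/\sigma_k(X)$ to \eqref{eq:AYX} gives $\sum s_i+\eta\sum t_i\le(1+\eta)k$. So $\sum t_i\le k+1$, and $\min t_i\ge e^{-\eta}(k+1)^{1-k}\ge1/K$. Thus $Y-X/K\in\ol\Gamma_k$, and $\tr X\le K\tr Y$. This is a contradiction.
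\end{proof}

\begin{proposition}\label{prop:C1b}
For each $\beta\in(0,1)$ there is $\eta=\eta(n,k,\beta)>0$ with the following property. Assume \eqref{eq:eta}, and let $w\in C^\infty(\ol B)$ be admissible with $w\le u-\delta$ on $\ol B\setminus B_{R-\delta}$, where $\delta>0$. Then
\[
 |u(x+z)+u(x-z)-2u(x)|\le C|z|^{1+\beta}
\]
whenever the segment $[x-z,x+z]$ lies in $\{w-u\ge\delta\}$. The constant depends only on $n,k,\beta,R,\delta,f_0,\|f_+\|_{C^2},\|w\|_{C^1}$ and $\|u\|_{L^\infty}$.
\end{proposition}

\begin{proof}
Let $v_0\in\mathcal V$ solve $\sigma_k(D^2v_0)=f_+$ (see \cite{CNS}), and let $v_{j+1}=v_j'$. By \eqref{eq:sandwich} and \eqref{eq:contract},
\[
 v_j\le v_{j+1}\le u,\qquad u-v_j\le\eta^j(u-v_0)\le C\eta^j .
\]
Put $\psi_j=w-v_j$. By \eqref{eq:sandwich}, the sets $\{\psi_j>0\}$ stay at a fixed distance from $\partial B$. So Lemma \ref{lem:Lip} bounds $Dv_j$ on them, uniformly in $j$.

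Let $P_j=\sup(\psi_j)_+^4\Delta v_j$. Since $\psi_{j+1}\le\psi_j$, Lemma \ref{lem:CW} with $U=\{\Delta v_{j+1}>eK\Delta v_j\}$ gives
\[
 P_{j+1}\le2n\max\{C_*,eKP_j\}.
\]
It also gives $P_0\le2nC_*$. Thus $P_j\le CK_1^j$, where $K_1=2neK$ does not depend on $\eta$.

On $\{w-u\ge\delta\}$ we have $\psi_j\ge\delta$, and so $|D^2v_j|\le CK_1^j$. The second difference of $u$ is therefore at most $C(K_1^j|z|^2+\eta^j)$. We may assume $0<|z|<1$. Taking the least $j$ with $(\eta/K_1)^j\le|z|^2$, we get the bound
\[
 C|z|^{2\log(1/\eta)/\log(K_1/\eta)} .
\]
The exponent tends to $2$ as $\eta\to0$.
\end{proof}

\section{Interior \texorpdfstring{$C^2$}{C2} regularity}\label{sec:reg}

\subsection{Approximating solutions and convergence}

Let $u$ be an admissible viscosity solution of \eqref{eq:main} with $f$ continuous. Let $B=B_R(0)$ with $\ol B\subset\Omega$. Choose smooth $f_\ell\to f$ and $\varphi_\ell\to u$ uniformly on $\ol B$. By \cite{CNS} there are admissible $u^\ell\in C^\infty(\ol B)$ with
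\[
 \sigma_k(D^2u^\ell)=f_\ell\ \text{ in }B,\qquad u^\ell=\varphi_\ell\ \text{ on }\partial B .
\]
Fix $\eps>0$. Since $G(A+2\eps I)\ge G(A)+c\eps$ on $\ol\Gamma_k$, for large $\ell$ no vertical translate of $u^\ell+\eps|x|^2$ touches $u$ from below in $B$, and no vertical translate of $u^\ell-\eps|x|^2$ touches it from above. Hence $u^\ell\to u$ uniformly on $\ol B$.

By Lemma \ref{lem:Lip}, $u$ is locally Lipschitz. By concavity of $G$, its mollifications satisfy $\sigma_k(D^2u_r)\ge\min_{\ol B}f$ in the interior. Using a slightly larger ball, we see that the assumptions of Section \ref{sec:current} hold on every closed ball in $\Omega$. Finally, the Hessian measure of $u$ is $f\,dx$, by weak continuity \cite{TW}.

\subsection{Regularity near a barrier}

We quote the following result. For H\"older $f$ it also follows from \cite[Theorem 1.1]{JLZ}.

\begin{theorem}[{Lyu \cite[Theorem 1.2 and Corollary 1.4]{Lyu}}]\label{thm:Lyu}
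Let $2\le k\le n$, and let $u$ be a continuous $k$-convex function on a domain, with Hessian measure $f\,dx$. Suppose that $f$ is continuous and lies between two positive constants, and that $u\in C^{1,\beta}_{\rm loc}$ for some $\beta\in(1-2/k,1)$. Then $u\in W^{2,p}_{\rm loc}$ for all $1<p<\infty$. If $f\in C^\alpha_{\rm loc}$ with $0<\alpha<1$, then $u\in C^{2,\alpha}_{\rm loc}$.
\end{theorem}

\begin{lemma}\label{lem:barrier}
Suppose that $u$ has a barrier $w$ at $0$ in $B$. Then, near $0$, $u$ belongs to $W^{2,p}$ for all $p<\infty$, and to $C^{2,\alpha}$ if $f\in C^\alpha_{\rm loc}$.
\end{lemma}

\begin{proof}
Fix $\beta\in(1-2/k,1)$, and take $\eta$ from Proposition \ref{prop:C1b}. Choose a smooth $f_+$ with $f<f_+<e^\eta f$ on $\ol B$. Choose $\delta>0$ so that $w\le u-2\delta$ on $\ol B\setminus B_{R-\delta}$ and $w\ge u+2\delta$ on $B_\delta$. For large $\ell$, Proposition \ref{prop:C1b} applies to $u^\ell$ with a constant independent of $\ell$. In the limit, the second differences of $u$ in $B_\delta$ are bounded by $C|z|^{1+\beta}$. So $u\in C^{1,\beta}_{\rm loc}(B_\delta)$, and Theorem \ref{thm:Lyu} applies.
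\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:leaf}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume \eqref{S}. Translate a given point of $\Omega$ to the origin and take $\ol B\subset\Omega$. If there were no barrier at $0$, Theorem \ref{thm:current} would give an affine $L$ with $\tau(E_L)=R^2/2$. Then $\cH^m(E_L)>0$ by Lemma \ref{lem:size}, contrary to \eqref{S}. So a barrier exists, and Lemma \ref{lem:barrier} gives the stated regularity.

Conversely, let $u\in C^2(\Omega)$. Then $D^2u\in\Gamma_k$ has rank at least $k$. So $E_L\subset\{Du=DL\}$ is locally contained in a $C^1$ submanifold of dimension $n-k$, and \eqref{S} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:leaf}]
Take $x_0=0$. By Lemma \ref{lem:barrier} there is no barrier at $0$ in $B_R$. Take the null current and the function $L$ from Theorem \ref{thm:current}, and put $Z=\supp\tau$. By Lemma \ref{lem:dual}, $Z$ is connected, contains $0$ and meets $\partial B_R$. By Lemma \ref{lem:size} and \eqref{eq:mass}, $\cH^m(Z\cap E_L)\ge c(n,k)R^m$. On an open set where $u$ is $C^2$ we have $a:D^2u_r\to a:D^2u>0$, so that set is $\tau$-null by \eqref{eq:mass}. Hence $Z\subset\Sigma$.
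\end{proof}

\subsection{A curved singular set}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $S=\{(\zeta,\zeta^2):\zeta\in\mathbb C\}\subset\mathbb C^2=\R^4$, and let $d$ be the distance to $S$. Near the origin put
\[
 u=d^\gamma g,\qquad\gamma=\tfrac43,\qquad g=1+9|x|^2 .
\]
For $n>4$ let $u$ be independent of the other variables. This does not change $\sigma_j(D^2u)$, and replaces $S$ by $S\times\R^{n-4}$.

Write $x=y+d\nu$, with $y\in S$ and $\nu$ a unit normal. Since $S$ is a holomorphic curve, its principal curvatures in the direction $\nu$ are $\pm\kappa(y)$, independently of $\nu$, and $\kappa(0)=2$. Use the frame formed by $\nu$, the other unit normal and the two principal directions. In it,
\[
 D^2d=\operatorname{diag}\Big(0,\ \frac1d,\ \frac{-\kappa}{1-\kappa d},\ \frac\kappa{1+\kappa d}\Big).
\]
The matrix $H=d^{2-\gamma}D^2u$ has entries
\begin{gather*}
 H_{11}=\gamma(\gamma-1)g+O(d),\qquad H_{22}=\gamma g+O(d^2),\qquad H_{1i}=\gamma d\,g_i\quad(i\ge2),\\
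 H_{33}=\frac{-\gamma g\kappa d}{1-\kappa d}+18d^2,\qquad H_{44}=\frac{\gamma g\kappa d}{1+\kappa d}+18d^2,
\end{gather*}
and the other off-diagonal entries vanish. So $\sigma_1(H),\sigma_2(H)>0$ for small $d$, and
\[
 f:=\sigma_3(D^2u)=\frac{\sigma_3(H)}{d^2}=\gamma^2(\gamma-1)g^2(36-2\gamma g\kappa^2)-\gamma^4g^3\kappa^2-\gamma^3g(g_3^2+g_4^2)+O(d).
\]
This is a smooth function of $(y,\nu,d)$ up to $d=0$, and its value at $d=0$ does not depend on $\nu$. Hence $f$ is Lipschitz in $x$. Moreover, $f(0)=\frac43\gamma^2>0$.

Thus $u$ is a smooth admissible solution off $S$, near the origin. At a point of $S$, no $C^2$ function touches $u$ from above. A function touching from below has zero gradient, so its Hessian is nonpositive on the tangent space of $S$. By (F2), a matrix in $\Gamma_3$ has positive trace on each subspace of codimension two, so this Hessian is not in $\Gamma_3$. Therefore $u$ is an admissible viscosity solution with singular set $S$. By the same trace property, a piece of an $m$-plane on which $u$ is affine must lie in the singular set, and the singular set contains no such piece.
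\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:alg}}\label{app}

By continuity we may assume that $A\in\Gamma_k$ is diagonal. If $s=0$, then \eqref{eq:alg1} follows from the Cauchy--Schwarz inequality and \eqref{eq:alg2} is trivial. So let $s=-\lambda_n>0$, which forces $k<n$. Note that $\lambda_i+2s\ge\max(|\lambda_i|,s)$. We set $\sigma_0=1$ and $\sigma_{-1}=0$.

\subsection{Preliminary inequalities}

Newton's inequality gives, for all real vectors,
\begin{equation}\label{eq:newton}
 \sigma_{j+1}\sigma_{j-1}\le\tfrac j{j+1}\sigma_j^2 .
\end{equation}
Let $Y\in\Gamma_{k-1}$ have size $n-1$, and let $t_*$ be the largest $t$ with $Y-tI\in\ol\Gamma_{k-1}$. The roots in (F3), for $X=I$, satisfy $\sum1/t_i=m\,\sigma_{k-2}(Y)/\sigma_{k-1}(Y)$. Hence
\begin{equation}\label{eq:tstar}
 \frac{t_*}k\le\frac{\sigma_{k-1}(Y)}{\sigma_{k-2}(Y)}\le mt_* .
\end{equation}

Next, let $\xi\in\Gamma_{k-1}\subset\R^{n-1}$ have entries at least $-s$. We claim that
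\begin{equation}\label{eq:lower}
 \sigma_k(\xi)\ge-C\big(s\,\sigma_{k-1}(\xi)+s^2\sigma_{k-2}(\xi)\big).
\end{equation}
We may assume that the least entry is $-s'<0$. Let $\sigma_j'$ denote the symmetric functions of the other entries, and let $1\le j\le k-2$. From $0<\sigma_{j+1}(\xi)=\sigma'_{j+1}-s'\sigma_j'$ and \eqref{eq:newton} we get $s'\sigma'_{j-1}\le\frac j{j+1}\sigma_j'$. Therefore
\[
 \sigma_j(\xi)=\sigma_j'-s'\sigma'_{j-1}\ge\frac{s'}j\,\sigma'_{j-1}\ge\frac{s'}j\,\sigma_{j-1}(\xi).
\]
Expanding $0\le\sigma_k(\xi+s'(1,\dots,1))$ in powers of $s'$ now gives \eqref{eq:lower}.

\subsection{Proof of \eqref{eq:alg1}}

It suffices to prove that, for each $i$,
\begin{equation}\label{eq:diag}
 a_{ii}\lambda_i^2\le C(\lambda_i+2s)(a:A)+Cs^2 ,
\end{equation}
because $|Az|_a\le\sum_i|z_i||\lambda_i|\sqrt{a_{ii}}$. Let $C_0$ be large. If $\lambda_i\le C_0s$, then \eqref{eq:diag} is clear. Otherwise put $t=C_0s^2/\lambda_i$ and $\xi=(\lambda|i)+t(1,\dots,1)$. Since $\lambda|i\in\Gamma_{k-1}$, \eqref{eq:tstar} gives $\sigma_{k-2}(\xi)\le k\sigma_{k-1}(\xi)/t$. By \eqref{eq:lower},
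\[
 \sigma_k(\lambda_i/2,\xi)\ge\sigma_{k-1}(\xi)\Big(\frac{\lambda_i}2-Cs-\frac{Cks^2}t\Big)>0
\]
if $C_0=C_0(n,k)$ is large. The lower symmetric functions of $(\lambda_i/2,\xi)$ are positive too, so this vector lies in $\Gamma_k$. Pairing the corresponding diagonal matrix with $a$ gives $0\le a:A-a_{ii}\lambda_i/2+t$, which implies \eqref{eq:diag}.

\subsection{Proof of \eqref{eq:alg2}}

Put $w_i=\sigma_{k-2}(\lambda|i)>0$. We first show that
\begin{equation}\label{eq:key}
 \sigma_{k-1}(\lambda|i)\ge\frac{s^2}{2k}\cdot\frac{w_i}{\lambda_i+2s}.
\end{equation}
For $i=n$, the inequality $\sigma_k(\lambda)>0$ reads $\sigma_k(\lambda|n)>s\sigma_{k-1}(\lambda|n)$. By \eqref{eq:newton}, $\sigma_{k-1}(\lambda|n)\ge sw_n$, which is enough.

For $i<n$, let $\sigma_j''$ denote the symmetric functions of $\lambda$ with $\lambda_i$ and $\lambda_n$ deleted. Then $\sigma_{k-2}''\ge w_i$. Write $\sigma''_{k-1}=(s+d)\sigma''_{k-2}$. Then $\sigma_{k-1}(\lambda|i)=d\sigma''_{k-2}$, so $d>0$, and it suffices to show that $(\lambda_i+2s)d\ge s^2/(2k)$. This is clear if $d\ge s/(2k)$. Otherwise we use
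\[
 0<\sigma_k(\lambda)=\lambda_i\,d\,\sigma''_{k-2}+\sigma_k''-s\sigma''_{k-1}
\]
and \eqref{eq:newton} to get
\[
 \lambda_id>(s+d)\Big(s-\frac{k-1}k(s+d)\Big)\ge\frac{s^2}{2k}.
\]
This proves \eqref{eq:key}.

Let $Y=A|_{\nu^\perp}\in\Gamma_{k-1}$. By (F2),
\[
 \sigma_{k-1}(Y)=\sum_i\nu_i^2\sigma_{k-1}(\lambda|i),\qquad\sigma_{k-2}(Y)=\sum_i\nu_i^2w_i .
\]
Both $w_i$ and $(\lambda_i+2s)^{-1}$ are nondecreasing in $i$. So \eqref{eq:key}, Chebyshev's sum inequality with weights $\nu_i^2$, and the Cauchy--Schwarz inequality give, for $z\neq0$,
\[
 \frac{\sigma_{k-1}(Y)}{\sigma_{k-2}(Y)}\ge\frac{s^2}{2k}\sum_i\frac{\nu_i^2}{\lambda_i+2s}\ge\frac{s^2}{2k}\cdot\frac{(z\cdot\nu)^2}{Q(z)} .
\]
Finally, if $Y'\in\Gamma_{k-1}$ acts on $\nu^\perp$, then $Y'+N\nu\otimes\nu\in\Gamma_k$ for large $N$. Since $a\nu=0$, it follows that $a:Y'\ge0$. Letting $Y'\to Y-t_*I$ and using \eqref{eq:tstar}, we obtain
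\[
 a:A=a:Y\ge t_*\ge\frac{\sigma_{k-1}(Y)}{m\,\sigma_{k-2}(Y)} .
\]
The last two displays prove \eqref{eq:alg2}. \qed

\end{document}
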